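\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Optimal Remainder in the Asymptotic Expansion of the Minimal Energy of a Two-Dimensional Log-Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\ms}{\mathcal S}
\newcommand{\V}{\mathcal V}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\Rem}{\mathcal R_V}
\newcommand{\indic}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\hal}{\tfrac12}
\numberwithin{equation}{section}
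\allowdisplaybreaks

\begin{document}
\maketitle

\begin{abstract}
B\'etermin and Sandier [Constr. Approx., 47:39--74, 2018] expanded the minimal energy of a planar log-gas of $n$ points, in an admissible and possibly weakly confining potential $V$, up to a remainder $o(n)$. We prove that for every admissible $V$ this remainder is at least $c\sqrt n$, with $c>0$, and is $o(\sqrt n\log n)$. Neither bound can be improved. The remainder has exact order $\sqrt n$ whenever the gradient of the equilibrium density is Dini continuous, for instance for the quadratic potential and for the logarithmic energy on the sphere. For other admissible potentials, dislocations push it arbitrarily close to the order $\sqrt n\log n$. The lower bounds use the sharp Gaussian minorants recently constructed for the triangular lattice.
\end{abstract}

\noindent\textbf{AMS Classification:} Primary 82B21, 41A60; Secondary 31C20, 52C35, 74E15.\\
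\textbf{Keywords:} Coulomb gas; Fekete points; Renormalized energy; Triangular lattice; Weak confinement; Surface energy; Dislocations.

\section{Introduction}
Consider $n$ points of the plane which repel each other logarithmically and are held together by a potential $V$. Their Hamiltonian is
$$w_n(x_1,\dots,x_n):=-\sum_{i\neq j}\log|x_i-x_j|+n\sum_{i=1}^nV(x_i),$$
and its minimizers are the weighted Fekete sets. To leading order, the minimum is $n^2I_V(\mu_V)$, where the equilibrium measure $\mu_V$ is the probability measure minimizing
$$I_V(\mu):=\iint\Big(\frac{V(x)+V(y)}2-\log|x-y|\Big)\,d\mu(x)\,d\mu(y).$$
We refer to Saff and Totik \cite{ST} for the classical theory, and to Hardy and Kuijlaars \cite{HK} for potentials growing only like $2\log|x|$, for which $\mu_V$ may fill the plane.

The next two terms were found by Sandier and Serfaty \cite{SS2} under strong confinement. B\'etermin and Sandier \cite[Theorem 1.1]{BS} obtained them for all admissible\footnote{See Definition \ref{adm}. Carried to the sphere, $\mu_V$ must have a positive $C^1$ density $m$ on a set with $C^1$ boundary.} potentials. With $m_V$ the density of $\mu_V$ and $W$ the renormalized energy of \cite{SS1}, their theorem says that the remainder defined by
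\begin{equation}\label{exp}
\inf w_n=I_V(\mu_V)n^2-\frac n2\log n+\Big(\frac1\pi\min_{\mathcal A_1}W-\frac12\int m_V\log m_V\Big)n+\Rem(n)
\end{equation}
satisfies $\Rem(n)=o(n)$.

Later work concerns both the constant and the remainder. Lower bounds for $\min W$ were given by Lauritsen \cite{Lau} and Marzo \cite{Mar}, and Petrache and Serfaty \cite{PS} reduced the minimality of the triangular lattice to a conjecture of Cohn and Kumar \cite{CK}. Computer-assisted proofs of universal optimality and of the minimality for $W$ appeared in the preprints \cite{OA1,OA2}. Muratov and Simon \cite{MS} have announced another proof of the latter, with rigidity estimates on flat tori. Expansions with a power-saving error, under strong confinement, are due to Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY} for the free energy, to Armstrong and Serfaty \cite{AS} for constant densities, and to Serfaty \cite{Se1}, \cite[Theorem 9.1]{Se2} for variable densities, including the minimal energy. These estimates give neither the sign nor the order of $\Rem(n)$.

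We find the optimal bounds on both sides, under the hypotheses of \cite{BS} and no others. Call \emph{modulus} a continuous, concave, nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$ and $\omega(t)\ge t$ on $[0,1]$. We say that $V$ has modulus $\omega$ if $\omega$ is a modulus of continuity of $\nabla m$. Every admissible potential has one.

\begin{thm}\label{main}
Let $V$ be an admissible potential with modulus $\omega$. There exist $c,C>0$ such that, for all large $n$,
\begin{equation}\label{bounds}
c\sqrt n\ \le\ \Rem(n)\ \le\ C\sqrt n\int_{1/\sqrt n}^1\frac{\omega(t)}t\,dt .
\end{equation}
In particular $\Rem(n)=o(\sqrt n\log n)$, and $\Rem(n)$ has exact order $\sqrt n$ if $\int_0^1\omega(t)\,dt/t<\infty$.
\end{thm}

The last case contains $V(x)=|x|^2$. One could hope that \eqref{exp} always continues with a term of order $\sqrt n$. This is false.

\begin{thm}\label{sharp}
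For every modulus $\omega$ there is an admissible potential $V$ with modulus $\omega$ such that
$$\limsup_{n\to\infty}\frac{\Rem(n)}{\omega(n^{-1/4})\sqrt n\,\log n}>0 .$$
\end{thm}

Since $\omega$ may tend to zero arbitrarily slowly, $o(\sqrt n\log n)$ is the best bound valid for all admissible potentials. Moreover, if $\omega(t)=|\log t|^{-b}$ near $0$, with $0<b<1$, the upper bound $\sqrt n(\log n)^{1-b}$ in \eqref{bounds} is attained along a subsequence. In the Dini case we do not prove that $\Rem(n)/\sqrt n$ converges.

The potential $\log(1+|x|^2)$ corresponds to the minimum $\E_{\log}(n)$ of $-\sum_{i\ne j}\log\|y_i-y_j\|$ over $n$ points of the unit sphere. Let $C_{BHS}=2\log2+\frac12\log\frac23+3\log\frac{\sqrt\pi}{\Gamma(1/3)}$ be the constant of Brauchart, Hardin and Saff \cite{BHS}.

\begin{cor}\label{sphere}
There exist $c,C>0$ such that, for all large $n$,
$$c\sqrt n\le\E_{\log}(n)-\Big(\frac12-\log2\Big)n^2+\frac n2\log n-C_{BHS}\,n\le C\sqrt n .$$
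\end{cor}

The lower bound in \eqref{bounds} has two sources. If the support of $\mu_V$ has a boundary, we show by a reflection argument that the boundary carries a positive surface energy. If it has none, curvature forces defects into the crystal. The upper bound comes from a polycrystal with grain boundaries at many scales. The logarithms are those of the Read--Shockley law \cite{RS,LL}, according to which a grain boundary of small angle $\theta$ costs $\theta|\log\theta|$ per unit length. The lower bounds rely on Theorem \ref{cert} below, quoted from \cite{OA1}. The construction for the upper bound does not.

Section \ref{sec2} collects what we need about the triangular lattice, and Section \ref{sec3} moves the problem to a large sphere. The two inequalities of Theorem \ref{main} are proved in Sections \ref{sec4} and \ref{sec5}, Theorem \ref{sharp} in Section \ref{sec6}, and Corollary \ref{sphere} in Section \ref{sec7}.

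\section{Renormalized Energy and the Triangular Lattice}\label{sec2}
We identify $\R^2$ with $\C$, write $B_r=B(0,r)$, and set $\hat f(\xi)=\int e^{-2\pi ix\cdot\xi}df(x)$. Let $\Lambda$ be the triangular lattice of density one, $a=(2/\sqrt3)^{1/2}$ its minimal distance, and $\T=\C/\Lambda$. If $A$ has a logarithmic singularity at $p$, its finite part is $A^*(p)=\lim_{x\to p}(A(x)+\log|x-p|)$.

Let $G_\Lambda$ be the solution of $-\Delta G_\Lambda=2\pi(\delta_0-1)$ on $\T$ with mean zero. The renormalized energy of $\Lambda$ is $\pi G_\Lambda^*(0)$, see \cite{SS1}. By the minimality of $\Lambda$ \cite{OA1,OA2},
$$\frac1\pi\min_{\mathcal A_1}W=\alpha:=G_\Lambda^*(0).$$
No other property of $W$ will be used.

A \emph{charge} is a finite combination of Dirac masses plus a bounded density with compact support. For an even kernel $A$ we put $A(f,g)=\iint A(x-y)\,df(x)\,dg(y)$ and $A[f]=A(f,f)$. If $A$ is singular, $A(0)$ is replaced here by $A^*(0)$.

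\subsection{Gaussian minorants and the Yukawa kernel}
Let $g_t(x)=e^{-\pi t|x|^2}$.

\begin{thm}[{\cite[Section 1.2]{OA1}}]\label{cert}
For every $t>0$ there is a real radial Schwartz function $k_t$ such that $k_t\le g_t$ and $\hat k_t\ge0$ everywhere, $k_t=g_t$ on $\Lambda\setminus\{0\}$, and $\hat k_t=0$ on $\Lambda^*\setminus\{0\}$, where $\Lambda^*$ is the dual lattice.
\end{thm}

These conditions define a closed set of pairs $(t,k)$ in a Polish space. By von Neumann's selection theorem we may therefore take $t\mapsto k_t$ Lebesgue measurable. Put $h_t=g_t-k_t\ge0$. For $0<\kappa\le1$ let $Y$, $H$, $K$ be the integrals of $g_t$, $h_t$, $k_t$ against the measure $e^{-\kappa^2/4\pi t}\frac{dt}{2t}$ on $(0,\infty)$. Then
$$Y=H+K,\qquad \hat Y(\xi)=\frac{2\pi}{4\pi^2|\xi|^2+\kappa^2},\qquad H\ge0,\qquad\hat K\ge0 .$$

\begin{lemma}\label{HK}
The function $K$ is continuous and, uniformly in $\kappa$,
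\begin{equation}\label{mom}
\hal-C\kappa^2\le\int H\le\hal,\qquad\int|x|^2H\le C,\qquad H^*(0)=\alpha+\hal+O(\kappa^2).
\end{equation}
If $t_0$ is a large enough absolute constant and $\ep=1/t_0$, there is $c>0$ such that
\begin{equation}\label{margin}
H(x)\ge c(|x|-a)^2\quad\text{for }|x|\le a+\ep .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Theta(t)=\sum_{p\in\Lambda}g_t(p)$ and $\vartheta=\Theta-1/t$. Then $\vartheta\to1$ at infinity, and by Poisson summation $\vartheta$ and $\vartheta'$ are $O(e^{-c/t})$ at $0$. The nonzero points of $\Lambda$ are minima of $h_t$, and those of $\Lambda^*$ are minima of $\hat k_t$. At these points the gradients vanish and the Laplacians are nonnegative. Poisson summation for $k_t$ and for $x\cdot\nabla k_t$ thus gives
\begin{equation}\label{poisson}
\hat k_t(0)-k_t(0)=\Theta(t)-1,\qquad\hat k_t(0)=-t\Theta'(t).
\end{equation}
Equivalently, $\int h_t=t\vartheta'$ and $h_t(0)=\vartheta+t\vartheta'$. Poisson summation for $|x|^2h_t$ and for $\Delta k_t$ gives
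$$4\pi^2\!\int|x|^2h_t=\sum_{\Lambda^*\setminus0}\Delta\hat h_t\le\sum_{\Lambda^*\setminus0}\Delta\hat g_t=4\pi\vartheta',\qquad 4\pi^2\!\int|\xi|^2\hat k_t=\sum_{\Lambda\setminus0}\Delta k_t\le\sum_{\Lambda\setminus0}\Delta g_t .$$
With $\gamma=e^{-\pi ta^2}$, we deduce for $t\ge1$ that
\begin{equation}\label{larget}
\int\hat k_t=k_t(0)\le Ct\gamma,\qquad\int|\xi|^2\hat k_t\le Ct^2\gamma .
\end{equation}
Since also $|k_t|\le k_t(0)\le1$, the integral defining $K$ converges uniformly. Integration in $t$ gives the first two claims of \eqref{mom}. Next,
$$-\log|x|=\int_0^\infty(g_t(x)-e^{-\pi t})\frac{dt}{2t},\qquad G_\Lambda(x)=\int_0^\infty\Big(\sum_{p\in\Lambda}g_t(x+p)-\frac1t\Big)\frac{dt}{2t}.$$
Hence
$$\alpha=\int_0^\infty(\vartheta-1+e^{-\pi t})\frac{dt}{2t},\qquad H^*(0)=\int_0^\infty\big(h_t(0)e^{-\kappa^2/4\pi t}-1+e^{-\pi t}\big)\frac{dt}{2t},$$
and the third claim follows from $h_t(0)=\vartheta+t\vartheta'$.

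Now let $t\in[t_0,t_0+1]$, and regard $g_t,h_t,k_t$ as functions of $r=|x|$. We have $k_t(r)=\int\hat k_t(\xi)J_0(2\pi r|\xi|)\,d\xi$, and the Bessel function satisfies $|J_0''(s)|\le Cs^{-1/2}$. By \eqref{larget} and H\"older's inequality,
$$|k_t''(r)|\le C\int|\xi|^{3/2}\hat k_t\le Ct^{7/4}\gamma\qquad(r\ge a/2).$$
On $[a/2,a+\ep]$ we have $g_t''\ge ct^2\gamma$ with $c$ absolute, so $h_t''\ge ct^2\gamma/2$ there if $t_0$ is large. Moreover $h_t(a)=h_t'(a)=0$, and $h_t\ge g_t(a/2)-Ct\gamma\ge\gamma$ on $[0,a/2]$. Integration over $[t_0,t_0+1]$ gives \eqref{margin}.
\end{proof}

\subsection{Counting defects}
We fix $t_0$ large, so that $\ep$ is a small absolute constant.

\begin{defi}
A point $p$ of a finite set $Z\subset\R^2$ is \textbf{regular} if exactly six other points of $Z$ lie within $1.1a$ of $p$, these six lie within $a+\ep$ of $p$, and the seven points are at mutual distances at least $a-\ep$.
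\end{defi}

The six neighbours then form a regular hexagon up to $O(\ep)$. For a charge $f=\sum_{p\in Z}w(p)\delta_p-\tilde w\,dx$, with weights $w,\tilde w$ taking values in $[0,2]$, we define the nonnegative quantities
$$P(f)=\sum_{p\ne q}w(p)w(q)H(p-q),\qquad\D(f)=P(f)+K[f].$$
The next lemma is a weighted analogue of the defect bound on tori announced in \cite[Theorem 2.10]{MS}.

\begin{lemma}\label{defects}
Given $c_1>0$, there are $r_1\ge10$, $\ep_1>0$ and $C$, independent of $f$ and $\kappa$, with the following property. Call $x\in\R^2$ \textbf{flat} if, on $B(x,11r_1)$, both weights are within $\ep_1$ of one constant $\bar w\ge c_1$. Call $x$ \textbf{good} if $B(x,r_1)$ meets $Z$ and all points of $Z\cap B(x,10r_1)$ are regular. Then the flat points which are not good can be covered by at most $C\D(f)$ unit discs.
\end{lemma}

\begin{proof}
Consider the flat points $x$ with $B(x,r_1)\cap Z=\emptyset$, together with the irregular points of $Z$ lying within $10r_1$ of a flat point. Let $E$ be a maximal $1$-separated subset of this set. It suffices to prove $\#E\le C\D(f)$.

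Choose $t\in[t_0,t_0+1]$ with $k_t[f]\le CK[f]$. We claim that, for $r_1$ large, all but $C\D(f)$ points $y\in E$ satisfy:
\begin{enumerate}
\item $k_t*f(y)\ge-c_1\gamma/100$;
\item the points of $Z\cap B(y,r_1)$ are at mutual distances at least $a-\ep^2$;
\item $\sum_{q\in Z\setminus B(y,r_1)}w(q)g_t(y-q)\le c_1\gamma/100$.
\end{enumerate}
Let $\lambda$ be the counting measure of the points violating (1), and $l$ their number. By Cauchy--Schwarz, $cl^2\le k_t(\lambda,f)^2\le k_t[\lambda]k_t[f]\le g_t[\lambda]k_t[f]\le Cl\,K[f]$. The points violating (2) number at most $CP(f)$, by \eqref{margin}. For (3), tile the plane by squares $\square$ of side $1/4$. By \eqref{margin}, $\sum_{q\in\square}w(q)\le4+CP_\square$, where $P_\square$ is the part of $P(f)$ coming from pairs in $\square$. The constants $4$ contribute at most $c_1\gamma/200$ to the sum in (3) if $r_1$ is large. The other contributions, summed over $y\in E$, total at most $CP(f)$. The claim follows.

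Suppose that some $y\in E$ satisfies (1)--(3). We have $\int(1+|x|^2)|k_t|\le C$ and $k_t\le g_t$. So, for $r_1$ large and $\ep_1$ small,
$$\sum_{q\in Z\cap B(y,r_1)}w(q)k_t(y-q)\ge\bar w\big(\hat k_t(0)-\gamma/20\big).$$
By \eqref{poisson}, $\hat k_t(0)\ge k_t(0)+6\gamma\ge6\gamma$. Thus the disc meets $Z$, so that $y$ is an irregular point of $Z$, and
$$\sum_{q\in Z\cap B(y,r_1),\,q\ne y}g_t(y-q)\ge5.5\,\gamma .$$
By (2), at most six of these $q$ lie within $1.1a$ of $y$, because any two of them subtend at $y$ an angle greater than $2\pi/7$. For $t_0$ large, each contributes at most $1.01\gamma$, and at most $\gamma/100$ if $|y-q|\ge a+\ep$. The remaining $q$ contribute at most $\gamma/100$ in total. Hence six points lie within $a+\ep$ of $y$, and $y$ is regular, a contradiction.
\end{proof}

\section{Equilibrium Problem and Splitting Formula}\label{sec3}
\subsection{Admissible potentials}
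We use the setting of \cite[Section 3]{BS}. Let $\ms$ be the sphere of centre $(0,0,1/2)$ and radius $1/2$, $N$ its north pole, and $T:\R^2\to\ms\setminus\{N\}$ the inverse stereographic projection. Then
$$\|Tx-Ty\|^2=\frac{|x-y|^2}{(1+|x|^2)(1+|y|^2)},\qquad\|Tx-N\|^2=\frac1{1+|x|^2}.$$
Put $\V(Tx)=V(x)-\log(1+|x|^2)$ and $\mu=T\#\mu_V$.

\begin{defi}[\cite{BS}]\label{adm}
A potential $V\in C^3(\R^2)$ is \textbf{admissible} if $\V$ is bounded below and $\mu=m\indic_\Sigma\,dx$, where $m\in C^1(\ms)$ is positive and $\Sigma\subset\ms$ is compact with $C^1$ boundary, possibly empty.
\end{defi}

For a measure $g$ on a sphere we write $U^g=-\int\log\|\cdot-y\|\,dg(y)$ and $I_0(g)=\int U^gdg$. If $g$ is a bounded density of total mass zero, then
\begin{equation}\label{dual}
I_0(g)=\frac1{2\pi}\int|\nabla U^g|^2=\sup_{v\in H^1}\Big(2\int vg-\frac1{2\pi}\int|\nabla v|^2\Big).
\end{equation}
The function $U=U^\mu$ is $C^1$. By the Frostman inequalities and continuity, $\zeta=U+\hal(\V-I_V(\mu_V)-I_0(\mu))$ is nonnegative on $\ms\setminus\{N\}$ and vanishes on $\Sigma\setminus\{N\}$. From now on, constants may depend on $V$ and $\omega$.

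\subsection{Splitting formula}
Let $R^2=n+1$ if $N\in\Sigma$, and $R^2=n$ otherwise. We blow up by the factor $R$ and set $\ms_R=R\ms$, $\Omega=R\Sigma$ and $\rho(x)=m(x/R)$. For a set $X\subset\Omega$ of $R^2$ points, let
$$f_X=\sum_{p\in X}\delta_p-\rho\indic_\Omega,\qquad F(X)=-\iint_{x\ne y}\log\|x-y\|\,df_X\,df_X .$$

\begin{lemma}\label{split}
There is $\psi\in C^1(\ms)$, independent of $n$, such that $\Rem(n)=\min_X\E(X)+O(\log n)$, where
$$\E(X):=F(X)+\int\psi(x/R)\,df_X-\int_\Omega\big(\alpha-\hal\log\rho\big)\rho .$$
The minimum is over the sets $X\subset\Omega$ of $R^2$ points, required to contain $RN$ if $N\in\Sigma$.
\end{lemma}

\begin{proof}
With $y_i=Tx_i$ and $y_0=N$,
$$w_n=-\sum_{0\le i\ne j\le n}\log\|y_i-y_j\|+n\sum_{i=1}^n\V(y_i).$$
As a function of one point $y_i$, $i\ge1$, this is $2(U^\nu-nU)+2n\zeta$ plus a constant, where $\nu$ counts the $n$ other points. The function $U^\nu-nU$ is lower semicontinuous, and superharmonic off $\Sigma$, so it attains its minimum on $\Sigma$. We may therefore move the points to $\Sigma$ one at a time without increasing $w_n$.

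Let $X$ consist of the $Ry_i$, $i\ge1$, together with $RN$ if $N\in\Sigma$. Take $\psi=2U$ if $N\in\Sigma$. Otherwise let $\psi$ be a $C^1$ extension of $-2\log\|\cdot-N\|$ from $\Sigma$. Expanding $F$ and using $\zeta(y_i)=0$, we find in both cases
$$w_n=n^2I_V(\mu_V)+2nU(N)+F(X)-R^2\log R+\int\psi(x/R)\,df_X+O(1).$$
Finally $m_V=(m\indic_\Sigma)(Tx)(1+|x|^2)^{-2}$, so that $-\hal\int m_V\log m_V=2U(N)-\hal\int_\Sigma m\log m$.
\end{proof}

We next smear the charges, following Onsager's idea. Fix a smooth radial probability density $\eta$ on $\R^2$ with small support, and let $\varphi$ be the compactly supported solution of $-\Delta\varphi=2\pi(\delta_0-\eta)$. A cap of chordal radius $s$ has area $\pi s^2$, so
$$\eta_p(x)=\rho(p)\,\eta\big(\sqrt{\rho(p)}\,\|x-p\|\big)$$
is a probability density on $\ms_R$. Let $\varphi_p\ge0$ solve $-\Delta\varphi_p=2\pi(\delta_p-\eta_p)$ and vanish outside the cap carrying $\eta_p$. Radial integration gives $\varphi_p=\varphi(\sqrt{\rho(p)}\|\cdot-p\|)+O(R^{-2})$.

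Put $\tilde f_X=\sum_{p\in X}\eta_p-\rho\indic_\Omega$. The potential of $f_X-\tilde f_X$ is $\sum\varphi_p$ plus a constant. Integrating it against the neutral charge $f_X+\tilde f_X$, with finite parts on the diagonal, we get
\begin{equation}\label{smear}
F(X)=I_0(\tilde f_X)+\sum_p\Big(\varphi_p^*(p)+\int\varphi_p\eta_p-2\int_\Omega\varphi_p\rho\Big)+\sum_{p\ne q}\Big(\varphi_p(q)+\int\varphi_p\eta_q\Big).
\end{equation}
In particular $I_0(\tilde f_X)\le F(X)+CR^2$. With \eqref{dual}, this gives for every Lipschitz function $v$
\begin{equation}\label{fluct}
\Big|\int v\,df_X\Big|\le CR\,\|\nabla v\|_\infty\big(F(X)+CR^2\big)^{1/2}.
\end{equation}

\section{Lower Bound}\label{sec4}
Let $X$ be a minimizer in Lemma \ref{split}. Since $\Rem(n)=o(n)$, \eqref{fluct} shows that $F(X)\le CR^2$. We introduce a large parameter $M$. In this section $c$ and $C$ do not depend on $M$, and $o(\cdot)$ refers to $R\to\infty$ with $M$ fixed.

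\subsection{Localization}
Let $L(x)=\min\{M\sqrt R,\ M+\frac1{10}\dist(x,\partial\Omega)\}$. A Whitney covering provides caps $B^j=B(z_j,L_j)$, with $L_j=L(z_j)$ and bounded overlap, and smooth functions $\chi_j\ge0$ supported in $B^j$, such that
$$\sum_j\chi_j^2=1\ \text{ on }\ms_R,\qquad|\nabla\chi_j|^2+|\nabla^2\chi_j|\le CL_j^{-2}.$$
Overlapping caps have comparable radii, and there are at most $C\int L^{-2}\le CR/M$ caps. Fix $c_1>0$, depending only on the overlap, such that $\max_j\chi_j\ge4c_1$ everywhere.

Let $\phi_j:\ms_R\to\C\cup\{\infty\}$ be the stereographic projection onto the tangent plane at $z_j$, followed by $z\mapsto\sqrt{\rho(z_j)}\,z/(1-b_jz)$. Write $|\phi_j'|$ for its conformal factor. We choose $b_j=O(1/R)$ so that $|\phi_j'|^2$ and $\rho$ agree to first order at $z_j$. Since $m$ is $C^1$, we have on $B^j$, uniformly in $j$,
\begin{equation}\label{sigma}
\rho=|\phi_j'|^2(1+\sigma_j),\qquad|\nabla\sigma_j|=o(1/R),\qquad|\sigma_j|=o(L_j/R)=o(R^{-1/2}).
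\end{equation}
Let $f_j=\phi_j\#(\chi_jf_X)$. In the $j$-th chart we use the kernels $Y_j,H_j,K_j$ of Section \ref{sec2} with $\kappa_j=C_0/L_j$. The following is a conformal version of the sliding inequality of Conlon, Lieb and Yau \cite{CLY}.

\begin{lemma}\label{loc}
If $C_0$ is large enough, then for every $\psi_0\in C^2(\ms)$
$$F(X)+\int\psi_0(x/R)\,df_X\ge\sum_j\Big(Y_j[f_j]-\sum_{p\in X}\chi_j(p)^2\log|\phi_j'(p)|\Big)-C\|\psi_0\|_{C^2}^2 .$$
\end{lemma}

\begin{proof}
First replace $f_X$ by a smooth density $f$ of mass zero. Let $v_j=(Y_j*f_j)\circ\phi_j$. By conformal invariance,
$$\int v_j\chi_jf=Y_j[f_j]=\frac1{2\pi}\int_{\ms_R}\big(|\nabla v_j|^2+\kappa_j^2|\phi_j'|^2v_j^2\big).$$
Put $v=\sum\chi_jv_j$, $A=\sum\chi_j\nabla v_j$ and $B=\sum v_j\nabla\chi_j$. Then $\nabla v=A+B$ and $|\nabla v|^2\le|A|^2+2\nabla v\cdot B$. Since $\sum\chi_j\nabla\chi_j=0$, an integration by parts gives
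$$\int\nabla v\cdot B=-\int v\sum_j\big((\nabla v_j-\chi_jA)\cdot\nabla\chi_j+v_j\Delta\chi_j\big).$$
Moreover $\sum|\nabla v_j-\chi_jA|^2=\sum|\nabla v_j|^2-|A|^2$. Young's inequality therefore yields
$$\int|\nabla v|^2\le\sum_j\Big(\int|\nabla v_j|^2+CL_j^{-2}\int_{B^j}v_j^2\Big).$$
Use $v-\Psi/2$ in \eqref{dual}, where $\Psi=\psi_0(\cdot/R)$, and note that $|\int\nabla v\cdot\nabla\Psi|\le R^{-2}\int v^2+R^2\int|\Delta\Psi|^2$. For $C_0$ large we obtain
$$I_0(f)+\int\Psi f\ge\sum_jY_j[f_j]-C\|\psi_0\|_{C^2}^2 .$$
The kernel $-\log\|x-y\|-\sum\chi_j(x)\chi_j(y)Y_j(\phi_jx-\phi_jy)$ is continuous, with diagonal value $\sum\chi_j^2(\log|\phi_j'|-Y_j^*(0))$. We conclude by letting $f$ converge weakly to $f_X$.
\end{proof}

\subsection{Surface energy in a half-plane}
Let $\N(Z)$ be the number of ordered pairs of distinct points of $Z$ at distance at most $1/2$.

\begin{lemma}\label{half}
Let $\Pi=\{x_2\ge0\}$, let $Z\subset\Pi$ be finite, and let $\kappa\le C/M$. Let $0\le\chi\le1$ be supported in a disc of radius $CM$, with $|\nabla\chi|^2+|\nabla^2\chi|\le CM^{-2}$. Put $f=\chi(\sum_{p\in Z}\delta_p-\indic_\Pi)$. For $M$ large there is a number $\D'\ge P(f)$ such that
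\begin{equation}\label{halfineq}
Y[f]\ge(\alpha-\hal)\sum_{p\in Z}\chi(p)^2+\hal\int_\Pi\chi^2+\frac16\D'-\frac C{\sqrt M}\big(M+\N(Z)\big).
\end{equation}
If $\chi\ge2c_1$ at some point of $\partial\Pi$, then $\D'\ge cM$.
\end{lemma}

\begin{proof}
Let $S=\sqrt M$. Fix an even Schwartz probability density $\varpi$ on $\R$ whose Fourier transform is nonnegative and supported in $[-1,1]$, and put $\varpi_S=S^{-1}\varpi(\cdot/S)$. For a charge $g$, let $g^s$ be its image under $(x_1,x_2)\mapsto(x_1+s,-x_2)$, and let $\bar g=\int g^s\varpi_S(s)\,ds$. With $\nu=\sum\chi(p)\delta_p$, set
$$\bar P=H(\nu,\bar\nu),\qquad\mathcal K=K[f]+K(f,\bar f),\qquad\D'=P(f)+\bar P+\mathcal K=\frac12\int\D(f+f^s)\varpi_S(s)\,ds .$$
We estimate the terms of the identity
\begin{equation}\label{ident}
Y[f]=\big(H[f]+H(f,\bar f)\big)+\mathcal K-Y(f,\bar f).
\end{equation}

\noindent\textbf{Step 1: The kernel $H$.} Let $\tilde\chi=\chi\indic_\Pi+\overline{\chi\indic_\Pi}$. Then
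$$H[f]+H(f,\bar f)=H^*(0)\sum\chi(p)^2+P(f)+\bar P-2\int H*\tilde\chi\,d\nu+\int_\Pi\chi\,H*\tilde\chi .$$
The difference $\tilde\chi-\chi$ vanishes inside $\Pi$ and is at most $C(S+|x_2|)/M$ outside. By \eqref{mom}, for $x\in\Pi$,
$$|H*\tilde\chi-\hal\chi|(x)\le\frac C{M^2}+\frac{CS}M\int_{|z|\ge x_2}(1+|z|)H(z)\,dz .$$
The last integral is a bounded, decreasing and integrable function of $x_2\ge0$. After removal of at most $\N(Z)$ points, $Z$ is $1/2$-separated. It follows that
$$H[f]+H(f,\bar f)=(\alpha-\hal)\sum\chi(p)^2+\hal\int_\Pi\chi^2+P(f)+\bar P+O\Big(\frac{M+\N(Z)}S\Big).$$

\noindent\textbf{Step 2: Interaction with the reflected charge.} Let $e=f+f^0$. Since $0\le\hat\varpi\le1$,
$$\mathcal K\ge\frac12\int\hat\varpi(S\xi_1)\hat K|\hat e|^2\,d\xi\ge0 .$$
The Fourier transform of $Y$ in the first variable is $\frac\pi\lambda e^{-\lambda|x_2|}$, where $\lambda=(4\pi^2\xi_1^2+\kappa^2)^{1/2}$. As $f$ is supported in $\Pi$,
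\begin{align*}
Y(f,\bar f)&=\int\hat\varpi(S\xi_1)\frac\pi\lambda\Big|\int\exp(-2\pi i\xi_1x_1-\lambda x_2)\,df\Big|^2d\xi_1\\
&=\int\hat\varpi(S\xi_1)\frac\lambda{4\pi}\Big|\int\hat e\,\hat Y\,d\xi_2\Big|^2d\xi_1 .
\end{align*}
Let $0\le\beta\le1$ be smooth, supported in $[-\frac1{10},\frac1{10}]$ and equal to $1$ near $0$. Let $A_1$ and $A_2$ denote the last expression with $\hat Y$ replaced by $\beta(\xi_2)\hat Y$ and by $(1-\beta(\xi_2))\hat Y$. Then $Y(f,\bar f)\le\frac32A_1+3A_2$.

At the frequencies occurring in $A_1$ we have $\hat Y\ge5$ and $|\hat H|\le\hal$, hence $\hat Y\le\frac{10}9\hat K$. Cauchy--Schwarz and $\int\hat Yd\xi_2=\pi/\lambda$ give $A_1\le\frac59\mathcal K$.

For $A_2$, define $G$ by $\hat G=\beta(\xi_1)(1-\beta(\xi_2))\hat Y$. All derivatives of $\hat G$ are integrable, uniformly in $\kappa$, so $G$ is bounded and rapidly decreasing. Since $\lambda\le C/S$ when $\hat\varpi(S\xi_1)\ne0$, Plancherel's theorem gives
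$$A_2\le\frac CS\int|G*e(x_1,0)|^2dx_1\le\frac CS\sum_\square\frac{|f|(\square)^2}{1+\dist(\square,\partial\Pi)^2}\le\frac CS\big(M+\N(Z)\big),$$
the sum being over a tiling by squares of side $1/4$. Inserting these bounds in \eqref{ident} proves \eqref{halfineq}.\medskip

\noindent\textbf{Step 3: Positivity.} Under the last hypothesis, $\chi\ge c_1$ on a segment $I\subset\partial\Pi$ of length $cM$. For $M$ large and $|s|\le S$, all points of $I$ are flat for $f+f^s$. Suppose that $\D'\le c'M$. Then there is $|s|\le S$ such that $f$ and $f^s$ have no common atom and $\D(f+f^s)\le Cc'M$. If $c'$ is small, Lemma \ref{defects} shows that half of $I$ consists of good points for $Z\cup Z^s$.

Every regular point has a neighbour lower than itself, and one higher than itself, by an amount between $0.48a$ and $0.88a$. Start from a point of $Z\cup Z^s$ within $r_1$ of a good $x\in I$, and take such steps towards $\partial\Pi$. We stay in $B(x,10r_1)$ and reach the strip $|x_2|\le0.45a$. Hence $Z$ contains at least $cM$ points $p$ with $p_2\le0.45a$ and $\chi(p)\ge c_1/2$.

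Their abscissas lie in an interval of length $CM$. By Cauchy--Schwarz, at least $cMS$ ordered pairs of them satisfy $|p_1-q_1|\le c''S$, where $c''$ is chosen so that $\varpi\ge c$ on $[-2c'',2c'']$. For such a pair $|p-q^s|\le0.91a$ whenever $|s-p_1+q_1|\le a/10$. By \eqref{margin}, the pair contributes at least $c/S$ to $\bar P$. Thus either $\D'>c'M$ or $\D'\ge\bar P\ge cM$.
\end{proof}

\subsection{Proof of the lower bound, the case $\Sigma\ne\ms$}
Let $Z_j=\phi_j(X\cap B^j)$. Put $\D_j=\D(f_j)$ if $B^j$ lies in the interior of $\Omega$, and $\D_j=0$ if $B^j$ misses $\Omega$. If $B^j$ meets $\partial\Omega$, then $L_j\le2M$. As $\partial\Sigma$ is $C^1$, there is then a half-plane $\Pi\supset\phi_j(\Omega\cap B^j)$ which coincides with $\phi_j(\Omega)$ in $\phi_j(B^j)$, up to a strip of width $o(1)$ along $\partial\Pi$. We let $\D_j$ be the number $\D'$ given by Lemma \ref{half} for $\Pi$, $Z_j$ and $\chi_j\circ\phi_j^{-1}$.

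\begin{prop}\label{coer}
For $M$ large, $\displaystyle\E(X)\ge\frac17\sum_j\D_j-\frac{CR}{\sqrt M}-o(R)$.
\end{prop}

\begin{proof}
Consider an interior cap, and regard $\chi_j,\sigma_j$ as functions in the chart. The background of $f_j$ is $\tilde w=\chi_j(1+\sigma_j)$. Since $H_j$ is even, \eqref{mom} and \eqref{sigma} give $H_j*\tilde w=\hal\tilde w+O(L_j^{-2})+o(1/R)$. Expanding $H_j[f_j]$, we get
$$Y_j[f_j]=\D_j+\sum_{p\in X}\chi_j^2(\alpha-\hal-\sigma_j)(p)+\hal\int_\Omega\chi_j^2(1+\sigma_j)\rho+\big(O(L_j^{-2})+o(1/R)\big)(L_j^2+\#Z_j).$$
For a boundary cap, replacing the background by $\chi_j\indic_\Pi$ changes it by $o(1)$ in $L^2$, and so changes $Y_j[f_j]$ by $o(1)(1+\#Z_j)$. Up to such an error, \eqref{halfineq} has the same two main terms as the last formula.

We have $\#Z_j\le CL_j^2+\N(Z_j)$. A pair $p,q$ counted in some $\N(Z_j)$ satisfies $\sum_i\chi_i(p)\chi_i(q)\ge\hal$, and is at distance at most $0.51$ in every chart containing it. By \eqref{margin}, $\sum\N(Z_j)\le C\sum\D_j$. All the errors therefore total at most
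$$CM^{-1/2}\Big(R+\sum_j\D_j\Big)+o(R).$$

We sum the main terms, together with the logarithmic terms of Lemma \ref{loc}. Define
$$A=\alpha-\hal-\hal\log\rho+\sum_j\chi_j^2\big(\hal\log(1+\sigma_j)-\sigma_j\big).$$
The sum equals
$$\sum_{p\in X}A(p)+\frac12\sum_j\int_\Omega\chi_j^2(1+\sigma_j)\rho=\int A\,df_X+\int_\Omega(\alpha-\hal\log\rho)\rho+O\big(R^2\max_j\|\sigma_j\|_\infty^2\big),$$
and the last term is $o(R)$ by \eqref{sigma}. Choose a smooth $\psi_0$ within $1/M$ of $\psi-\hal\log m$ in $C^1$. By \eqref{sigma}, the gradient of $A+(\psi-\psi_0)(\cdot/R)$ is at most $C/(MR)$ for large $R$. By \eqref{fluct}, the integral of this function against $f_X$ is $O(R/M)$. Lemma \ref{loc} now gives the result.
\end{proof}

Suppose $\Sigma\ne\ms$. The sets $\{\chi_j\ge4c_1\}$ cover $\partial\Omega$, so at least $cR/M$ of them meet it. For each of these, $\D_j\ge cM$ by Lemma \ref{half}. Hence $\E(X)\ge(c-CM^{-1/2})R-o(R)$. Fixing $M$ large proves the lower bound in \eqref{bounds}.

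\subsection{Proof of the lower bound, the case $\Sigma=\ms$}
We work in the chart $x\mapsto RT(x/R)$, and $\rho$ now denotes the density $m_V(x/R)$ in this chart. A \emph{lattice map} on an open set is a family of local maps $u$ into $\C$, any two of which differ locally by a symmetry $z\mapsto e^{ik\pi/3}z+b$, $b\in\Lambda$. The quantity
$$e(u)=\dist^2\big(Du,\sqrt\rho\,SO(2)\big)+|D^2u|^2$$
is then well defined. We construct such a map from the bonds of the configuration, as is usual in crystallization problems \cite{Th}.

\begin{lemma}\label{develop}
Let $\Sigma=\ms$ and $A>0$. There are a finite set $\mathcal B$ and a smooth lattice map $u$ on $G=\{x\in B_{AR}:\dist(x,\mathcal B)>1\}$ such that $|Du|\le C_A$ and
$$\#\mathcal B+\int_Ge(u)\le C_A\sum_j\D_j+o(R).$$
\end{lemma}

\begin{proof}
Every point is flat in each chart $j$ for which $\chi_j\ge4c_1$ there. By Lemma \ref{defects} we can choose $\mathcal B$, with $\#\mathcal B\le C_A\sum\D_j$, so that every $x\in G$ is good in such a chart.

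Near $x$, join neighbouring points by bonds. By \eqref{sigma}, the bonds do not depend on the chart. They do not cross, since crossing bonds would have two endpoints within $1.1a/\sqrt2$ of each other. Each point is surrounded by six nearly equilateral triangles. The union of these triangles is open and closed in the disc of radius $5r_1$ about $x$ in the chart, and is not empty, so they triangulate this disc. Map one triangle onto a triangle of $\Lambda$, preserving orientation, and continue across the bonds. As six triangles meet at each vertex, this defines a piecewise affine lattice map.

For a bond $pq$ near $x$, \eqref{margin} and \eqref{sigma} give
$$\big(\sqrt{\rho(p)}\,|p-q|-a\big)^2\le C\chi_j(p)\chi_j(q)H_j(\phi_jp-\phi_jq)+o(1/R).$$
Up to $O(R^{-2})$, the left-hand sides control $\dist^2(Du,\sqrt\rho\,SO(2))$ on each triangle. They also control the squared jump of $Du$ across a bond, because the two affine maps agree along the bond. It remains to mollify at a small fixed scale, which commutes with the symmetries, and to sum over the bonds.
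\end{proof}

Suppose that $\liminf\E(X)/R\le0$. By Proposition \ref{coer}, Lemma \ref{develop} and a diagonal argument in $M$ and $A$, we find a subsequence along which $A\to\infty$ and $\#\mathcal B+\int_Ge(u)=o(R)$. The bound on $Du$ is uniform, since $|Du|\le C\sqrt\rho$ by construction.

Let $\xi$ be a cutoff with bounded gradient, equal to $0$ within distance $2$ of $\mathcal B$ and to $1$ beyond distance $3$. The function $q=\xi(\partial u)^6$ is single-valued and bounded, and
$$\bar\partial q=\partial\big(6\xi(\partial u)^5\bar\partial u\big)+O\big(|\nabla\xi|+e(u)\big).$$
Thus $q_R(x)=q(Rx)$ satisfies $\bar\partial q_R=\partial a_R+b_R$, with $a_R\to0$ in $L^2_{loc}$ and $b_R\to0$ in $L^1_{loc}$. On any disc, subtracting the Beurling transform of $a_R$ and the Cauchy transform of $b_R$ changes $q_R$ by $o(1)$ in $L^1$ and makes it holomorphic. A subsequence therefore converges in $L^1_{loc}$ to an entire function, whose modulus is $m_V^3$. But $m_V$ is positive and tends to $0$ at infinity, which contradicts Liouville's theorem. The lower bound in \eqref{bounds} is proved.

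\section{Upper Bound}\label{sec5}
Put $R_\omega=R\int_{1/R}^1\omega(t)\,dt/t$, so that $R_\omega\ge R/2$. By Lemma \ref{split}, we must find a configuration with $\E(X)\le CR_\omega$. Most of its points will be the preimages of one point under an almost conformal map into $\T$.

Let $\Gamma$ be the union of $\partial\Omega$ and the equator. We identify each hemisphere of $\ms_R$ with $B_R$ by a stereographic chart, in which the density is again called $\rho$. On $B_{10R}$ we have $c\le\rho\le C$, $|\nabla\rho|\le C/R$ and
$$|\nabla\rho(x)-\nabla\rho(y)|\le CR^{-1}\omega(|x-y|/R).$$
The next two subsections take place in one chart, and only squares meeting $B_{2R}$ are considered.

\subsection{Local crystals}
We approximate a rotation field which is not a gradient by piecewise affine functions on successively finer grids, in the spirit of Alberti \cite{Al}.

Let $\tau$ be the largest number of the form $2^{-i}$ with $\tau^2\omega(\tau)\le1/R$. Then $\tau^2\omega(\tau)\ge1/(8R)$ and $cR^{-1/2}\le\tau\le R^{-1/3}$. Let $t_k=\max(2^{-2^k},\tau)$ for $0\le k\le k_*$, where $k_*$ is the first index with $t_k=\tau$. Let $\Gamma_k$ be the nested square grids of mesh $Rt_k$.

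To each square $S$ of level $k$ we attach an affine holomorphic function $h_S$. Its real part is the first-order Taylor polynomial of $\hal\log\rho$ at the centre of $S$. Its imaginary part at the centre is $0$ if $k=0$, and otherwise equals that of $h_{\hat S}$ at this point, where $\hat S$ is the parent of $S$. For $k\ge1$ the Cauchy--Riemann equations give
\begin{equation}\label{angles}
|\mathrm{Im}(h_S-h_{\hat S})|\le C\theta_k\ \text{ on }5S,\qquad\theta_k:=t_k\,\omega(t_{k-1}).
\end{equation}
Set $\theta_0=1$, and note that $\sum_{i\ge k}\theta_i\le C\theta_k$. Define the $1$-Lipschitz function
$$\lambda(x)=\min\Big\{R\tau,\ 1+\dist(x,\Gamma),\ \min_{0\le k\le k_*}\big(\theta_k^{-1}+\dist(x,\Gamma_k)\big)\Big\}\ge c .$$
Consider the maximal squares $Q$, in the dyadic subdivision of these grids, whose side satisfies $\ell_Q\le10^{-4}\inf_Q\lambda$. Then $\lambda$ is comparable to $\ell_Q$ on $100Q$, the squares $100Q$ have bounded overlap, and the sides of touching squares differ by a factor at most $2$.

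The grid $\Gamma_k$ has length $O(R/t_k)$, and $\theta_k\ge t_{k-1}^3$. Therefore
\begin{align}
\sum_Q\log(2+\ell_Q)&\le C\int_{B_{3R}}\frac{\log(2+\lambda)}{\lambda^2}\le C\tau^{-2}\log R+C\sum_k\frac R{t_k}\theta_k\log(2+\theta_k^{-1})\notag\\
&\le CR+CR\sum_{k\le k_*}\omega(t_k)\log\frac1{t_k}\le CR_\omega .\label{budget}
\end{align}
The last step uses $\omega(t)\log(1/t)\le2\int_t^{\sqrt t}\omega(s)\,ds/s$.

Each $Q$ lies in a square $S$ of level $k_*$. Let $u_Q$ be a primitive of $e^{h_S}$. On $100Q$ we have $|u_Q^{(i+1)}|\le C_iR^{-i}$ for $i\ge0$. Since $\tau\omega(\tau)\le1/(R\tau)\le1/\ell_Q$, Taylor's formula gives there
\begin{equation}\label{taylor}
\big||u_Q'|^2-\rho\big|\le C\ell_Q^{-1},\qquad\big|\nabla(|u_Q'|^2-\rho)\big|\le C\ell_Q^{-2}.
\end{equation}
If $Q'$ meets $50Q$, we also have
\begin{equation}\label{mismatch}
|u_Q'-u_{Q'}'|\le C\ell_Q^{-1}\quad\text{on }100Q .
\end{equation}
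Indeed, suppose that $k$ is the first level at which $Q$ and $Q'$ lie in different squares. Then $\dist(\cdot,\Gamma_k)\le\lambda/2$ on $Q$, so $\theta_k\le2/\lambda$. The arguments of $u_Q'$ and $u_{Q'}'$ differ by $O(\theta_k)$ by \eqref{angles}, and their moduli are compared by \eqref{taylor}.

\subsection{Gluing with dislocations}
\begin{lemma}\label{glue}
There is a set $\mathcal Z$, consisting of the corners of the squares $Q$ and at most two more points in each, with the following property. Let $r=\dist(\cdot,\mathcal Z)$. On $B_R\cap\{r>2\}$ there are a $C^1$ map $u$ into $\T$, locally of class $W^{2,4}$, and a vector field $B$ such that
$$|Du-Du_Q|\le\frac Cr\ \text{ on }2Q,\qquad\det Du=\rho+\dv B,\qquad|B|\le\frac Cr,\qquad\int_{\{r>3\}}\osc\le CR_\omega .$$
Here $\osc(x)$ is the oscillation of $Du$ on $B(x,1)$.
\end{lemma}

For any such set $\mathcal Z$ we have $r\le\ell_Q$ on $Q$. Hence, by \eqref{budget},
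\begin{equation}\label{rint}
r\le1+\dist(\cdot,\Gamma),\qquad\int_{B_R}\min(1,r^{-2})\le CR_\omega .
\end{equation}

\begin{proof}
\textbf{Step 1: Matching modulo $\Lambda$.} For a segment $e$, consider the rhombus with diagonal $e$ and angle $\pi/10$ at the ends of $e$. Let $\chi_e$ be a function on it, equal to $0$ near the part of the boundary on one side of $e$ and to $1$ near the other part. We take it smooth except at the ends, with $|\nabla^i\chi_e|\le C_id^{-i}$, where $d$ is the distance to the ends.

If $Q$ and $Q'$ share the segment $e$, then \eqref{mismatch} provides $b\in\Lambda$ with $|u_{Q'}+b-u_Q|\le C$ on the rhombus. There we put $u=u_Q+\chi_e(u_{Q'}+b-u_Q)$. Elsewhere in $Q$ we put $u=u_Q$. Modulo $\Lambda$, this map is smooth away from the corners. By \eqref{mismatch} and Cauchy's estimates,
\begin{equation}\label{derivs}
|D^i(u-u_Q)|\le C_ir^{-i}\quad\text{on }20Q,\quad i\ge1 .
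\end{equation}

\noindent\textbf{Step 2: Balancing the charge of each square.} Let $(\beta_Q)$ be a partition of unity subordinate to the squares $1.1Q$, with $|\nabla^i\beta_Q|\le C_i\ell_Q^{-i}$. Let $\xi_0$ be a cutoff with bounded derivatives, equal to $0$ on $\{r\le1\}$ and to $1$ on $\{r\ge2\}$, obtained as a product of one fixed cutoff about each point of $\mathcal Z$. Put
$$g_Q=\beta_Q\xi_0\big(\det Du-|u_Q'|^2\big)+\beta_Q\big(|u_Q'|^2-\rho\big).$$
Then $\sum g_Q=\det Du-\rho$ on $\{r>2\}$, and $|\int g_Q|\le C\ell_Q$.

On $\hal Q$ we have $u=u_Q$ and $\beta_Q=1$. Take a segment $e=[z,z']$ in $\frac14Q$ starting at the centre, and $b\in\Lambda$. Replace $u$ by $u_Q+\chi_eb$ on the rhombus of $e$, and add $z,z'$ to $\mathcal Z$. The integral of $\det Du$ changes by $\pm\det(b,u_Q(z')-u_Q(z))$. If $|b|$ is a large constant, we can choose $z'$, by continuity, so that this equals $-\int g_Q$. The cutoff $\xi_0$ affects these changes only by $O(1)$. After doing this in every square, \eqref{derivs} still holds, and $q_Q:=\int g_Q=O(1)$.\medskip

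\noindent\textbf{Step 3: Correcting the Jacobian.} Let $\gamma_Q$ be a smooth radial bump of mass one and radius $\ell_Q$, centred at a corner $z_Q$ of $Q$. We claim that there is a field $A_Q$, supported in $20Q$, such that
\begin{gather*}
\dv A_Q=g_Q-q_Q\gamma_Q,\qquad|A_Q|\le C,\qquad|\nabla A_Q|\le C/r,\\
|\nabla^2A_Q|\le Cr^{-2}+d_Q,\qquad\|d_Q\|_{L^4}\le C\ell_Q^{-3/2}.
\end{gather*}
The set $\mathcal Z\cap5Q$ has boundedly many points. Split the first term of $g_Q$ with the weights $|x-z|^{-4}/\sum_{z'}|x-z'|^{-4}$, where $z,z'\in\mathcal Z\cap5Q$. By \eqref{derivs}, the pieces satisfy $|\nabla^ig_z|\le C|x-z|^{-1-i}$ for $i\le2$. The field
$$(x-z)\int_0^1g_z\big(z+s(x-z)\big)s\,ds$$
has divergence $g_z$, and its derivatives of order $i\le2$ are $O(|x-z|^{-i})$. Multiply these fields by a cutoff equal to $1$ on $10Q$ and supported inside $20Q$. By \eqref{taylor}, the part of $g_Q-q_Q\gamma_Q$ still to be produced has compact support in $20Q$, mean zero, and gradient $O(\ell_Q^{-2})$. Bogovskii's operator, a right inverse of the divergence which is bounded from $W_0^{1,4}$ to $W^{2,4}_0$ \cite[Section III.3]{Ga}, and Morrey's inequality complete the proof of the claim.

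In complex notation, put $w=-\sum_QA_Q/\overline{u_Q'}$. Then $|w|\le C$ and $|Dw|\le C/r$. The adjugate matrix $\adj Du_Q$ is multiplication by $\overline{u_Q'}$. On $\{r>2\}$, Piola's identity and \eqref{derivs} give
\begin{align*}
\det D(u+w)&=\det Du+\dv\big(\adj(Du+\hal Dw)w\big)\\
&=\det Du+\dv\Big(-\sum A_Q+O(1/r)\Big)=\rho+\sum q_Q\gamma_Q+\dv O(1/r).
\end{align*}
Moreover $\gamma_Q-\delta_{z_Q}$ is the divergence of a radial field which is $O(1/r)$ and supported in $B(z_Q,\ell_Q)$. So $u+w$ has the first three properties. Its second derivatives are bounded by $C(r^{-2}+R^{-1}+\sum d_Q\indic_{20Q})$. By Morrey's and H\"older's inequalities, each $d_Q$ contributes $O(1)$ to $\int\osc$. The last property follows from \eqref{budget} and \eqref{rint}.
\end{proof}

\subsection{Construction of the configuration and conclusion}
We now view $u$, $r$ and the squares meeting $\overline{B_R}$, for both hemispheres, on $\ms_R$. Recall that Dirichlet integrals are conformally invariant. Let $\Phi_0$ be the solution of $-\Delta\Phi_0=2\pi(\eta-1)$ on $\T$ with mean zero, and $e_0=\int\Phi_0\eta=\frac1{2\pi}\int_\T|\nabla\Phi_0|^2$. From $G_\Lambda=\Phi_0+\varphi-\int\varphi$ and $\Phi_0(0)-e_0=\int\varphi(\eta-1)$ we get
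\begin{equation}\label{alpha}
\alpha=e_0+\varphi^*(0)+\int\varphi\eta-2\int\varphi .
\end{equation}
We translate $u$ by an element $y\in\T$, over which we shall average, as for the floating crystal of \cite{LLS}. All bounds below are uniform in $y$.\medskip

\noindent\textbf{Step 1: The crystal points.} Let $r_0$ be a large constant and $X_0=\{p\in\Omega:r(p)>r_0,\ u(p)=0\}$. On discs of fixed radius in $\{r>r_0\}$, the map $u$ is within $O(1/r)$ of a similarity in $C^1$. Hence $X_0$ is separated, and it meets every disc of some fixed radius in $\Omega\cap\{r>r_0\}$. The function $\eta(u)\det Du$ is a sum of probability densities, one near each $p\in X_0$. Each of them differs from $\eta_p$ by $O(1/r)$, hence by the divergence of a field $O(1/r)$ supported near $p$.

The field $-\frac1{2\pi}\adj(Du)(\nabla\Phi_0)(u)$ has divergence $(\eta(u)-1)\det Du$, and $\adj Du=Du^{\mathsf T}+O(1/r)$. Adding $B$ and the local corrections, we obtain on $\Omega\cap\{r>\frac32r_0\}$ a field $E$ with
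$$\dv E=\sum_{p\in X_0}\eta_p-\rho,\qquad E=-\frac1{2\pi}\nabla(\Phi_0\circ u)+O(1/r).$$
Let $\xi$ be a cutoff with $|\nabla\xi|\le C/r_0$, equal to $1$ on $\Omega\cap\{r\ge3r_0\}$ and to $0$ outside $\Omega\cap\{r>2r_0\}$. Put $\Omega_1=\Omega\cap\{r\ge4r_0\}$ and $X_1=X_0\cap\Omega_1$. On the whole sphere,
$$\dv(\xi E)=\sum_{p\in X_1}\eta_p-\rho\indic_\Omega+\sigma,\qquad\sigma:=(1-\xi)\rho\indic_\Omega+\xi\sum_{p\in X_0\setminus X_1}\eta_p+\nabla\xi\cdot E .$$

\noindent\textbf{Step 2: The remaining points.} Partition $\ms_R$ into cells of bounded diameter, each containing a disc of a large radius independent of $r_0$. A cell meeting the support of $\nabla\xi$ contains the support of some $\eta_p$ with $p\in X_0\setminus X_1$, so its $\sigma$-mass is at least $c-C/r_0$. We fix $r_0$ so that this is positive. Every cell then has $\sigma$-mass in $[0,C]$.

Assign each cell on which $\sigma\not\equiv0$ to a square $Q$ which it meets within $\Omega\cap\{r\le5r_0\}$. Each $Q$ receives boundedly many cells, of total mass $s_Q\in[0,C]$, and $\sum s_Q=R^2-\#X_1$ is an integer. Take a spanning tree of the intersection graph of the squares, and list the squares in depth-first order. Let $k_Q\ge0$ be the increments of the integer parts of the partial sums of the $s_Q$. Then $\sum k_Q=\sum s_Q$, and $k_Q=0$ if $s_Q=0$. A vertex and its descendants form an interval of the list, so the sum of $s_Q-k_Q$ over them lies in $(-1,1)$.

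For each $Q$, place $k_Q$ points in $\Omega$ within a bounded distance of one of its cells. Since $\partial\Sigma$ is $C^1$, we can place them one after another so that they form, with $X_1$, a $c$-separated set. Call them $X_2$. Then $X=X_1\cup X_2$ has $R^2$ points, and $\#X_2\le CR_\omega$.

Let $v\in H^1(\ms_R)$, let $v_Q$ be its mean on $Q$, and let $Q^+$ be the $(10\ell_Q+C)$-neighbourhood of $Q$. The mean of $v$ on a unit disc in $Q^+$ differs from $v_Q$ by at most $C\sqrt{\log(2+\ell_Q)}\,\|\nabla v\|_{L^2(Q^+)}$. Also, $|\sum(s_Q-k_Q)v_Q|$ is at most the sum of $|v_Q-v_{Q'}|$ over the edges of the tree. By Poincar\'e's inequality and \eqref{budget},
$$\Big|\int v\Big(\sigma-\sum_{p\in X_2}\eta_p\Big)\Big|\le C\sum_Q\sqrt{\log(2+\ell_Q)}\,\|\nabla v\|_{L^2(Q^+)}\le C\sqrt{R_\omega}\,\|\nabla v\|_{L^2}.$$
Let $\Phi=\xi\,\Phi_0\circ u$. Together with Step 1, \eqref{dual} and \eqref{rint}, this shows that $I_0(\tilde f_X+\Delta\Phi/2\pi)\le CR_\omega$, that is,
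\begin{equation}\label{trial}
I_0(\tilde f_X)\le2\int\Phi\tilde f_X-\frac1{2\pi}\int|\nabla\Phi|^2+CR_\omega .
\end{equation}

\noindent\textbf{Step 3: The energy.} The function $\Phi_0$ is invariant under rotation by $\pi/3$. Hence $\int_\T\nabla\Phi_0\otimes\nabla\Phi_0=\pi e_0\,\mathrm{Id}$, and the symmetric part of $\int\eta\,\nabla\Phi_0\otimes x$ is a multiple $e_1\mathrm{Id}$ of the identity. As $\eta$ is radial, polar decomposition gives, for matrices $A$ near $SO(2)$,
$$\int\Phi_0(Ax)\eta(x)\,dx=e_0+e_1(\det A-1)+O\big(\dist^2(A,SO(2))\big).$$
With $J=\det Du$, we deduce for $p\in X_1$ that
$$\int\Phi\eta_p=e_0+e_1(J/\rho-1)(p)+O\big(r(p)^{-2}+\osc(p)+R^{-1}\big).$$
For $p\in X_2$ this integral is $O(1)$.

Write $\langle\cdot\rangle$ for the average over $y\in\T$. By the area formula, $\langle\sum_{X_1}v(p)\rangle=\int_{\Omega_1}vJ$ for any function $v$ independent of $y$. In particular $\int_{\Omega_1}J=R^2+O(R_\omega)$. By \eqref{rint}, the same holds for $\int_{\Omega_1}\rho$, and
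$$\int_{\Omega_1}J(J/\rho-1)=\int_{\Omega_1}\big(J-\rho+O(r^{-2})\big)=O(R_\omega).$$
Since $\langle\Phi\rangle=0$, the term $\int\Phi\tilde f_X$ is on average $e_0R^2+O(R_\omega)$. Furthermore
$$\Big\langle\frac1{2\pi}\int|\nabla\Phi|^2\Big\rangle\ge\frac{e_0}2\int_{\Omega_1}|Du|^2\ge e_0\int_{\Omega_1}J\ge e_0R^2-CR_\omega .$$
So for some $y$ the right-hand side of \eqref{trial} is at most $e_0R^2+CR_\omega$.

If $N\in\Sigma$, we move the point $p\in X$ nearest to $RN$ to $RN$, and count it in $X_2$. The set remains separated, $I_0(\eta_{RN}-\eta_p)\le C\log R$, and $\int\Phi\tilde f_X$ changes by $O(1)$. Thus \eqref{trial} persists, and in all cases $I_0(\tilde f_X)\le e_0R^2+CR_\omega$.

We conclude with \eqref{smear}. By \eqref{alpha}, the term of index $p$ in the first sum is $\alpha-e_0-\hal\log\rho(p)+O(1/R)$ if $p\in X_1$, and is $O(1)$ otherwise. The pair terms vanish unless one of the points is in $X_2$, and they total $O(R_\omega)$ by separation. Hence
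$$F(X)\le\alpha R^2-\frac12\sum_{p\in X}\log\rho(p)+CR_\omega .$$
By \eqref{fluct}, the integrals of $\log\rho$ and of $\psi(\cdot/R)$ against $f_X$ are $O(R)$. Therefore $\E(X)\le CR_\omega$, and Theorem \ref{main} is proved.

\section{Optimality of the Upper Bound}\label{sec6}
\subsection{The logarithmic cost of dislocations}
We use the ball construction of Jerrard \cite{Je} and Sandier \cite{Sa}, with an intermediate removal of neutral clusters as in Ginster \cite{Gi}. We also use the rigidity theorem of Friesecke, James and M\"uller \cite[Theorem 3.1]{FJM}: on a bounded Lipschitz domain, every $u\in H^1$ satisfies $\|Du-O\|_{L^2}\le C\|\dist(Du,SO(2))\|_{L^2}$ for some $O\in SO(2)$, and $C$ is invariant under scaling.

\begin{lemma}\label{disloc}
There are $c_0,C>0$ with the following property. Let $u,\mathcal B,G$ be as in Lemma \ref{develop} with $A=2$. Consider concentric discs $D_\ell\subset D_{2\ell}\subset D_{3\ell}\subset B_R$, indexed by their radii, with $\ell$ large. If
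$$E:=1+\#(\mathcal B\cap D_{3\ell})+\int_{G\cap D_{3\ell}}e(u)\le c_0\log^2\ell,$$
then some holomorphic function $h$ on $D_\ell$ satisfies $\int_{D_\ell}\big||h|-\sqrt\rho\big|\le C\ell\sqrt E$.
\end{lemma}

\begin{proof}
\textbf{Step 1: One annulus.} Let $B$ be a disc with centre $z_B$ and radius $s\in[\ell^{1/10},\ell^{1/3}]$. Suppose that a lattice map $u$ is defined on $2B\setminus B$, with
$$E_B:=\ell^{-1/2}+\int_{2B\setminus B}\dist^2(Du,\sqrt\rho\,SO(2))\le CE .$$
The term $\ell^{-1/2}$ absorbs the variation of $\rho$ on $2B$, which contributes $O(s^4/R^2)$. Apply the rigidity theorem on successive overlapping half-annuli. The rotation acquired by $u$ after one turn is $O(\sqrt{E_B}/s)$. It is a multiple of $\pi/3$, hence trivial. So $Du$ is single-valued and within $C\sqrt{E_B}$, in $L^2$, of a constant matrix in $\sqrt{\rho(z_B)}\,SO(2)$. Integration over circles shows that the period $b\in\Lambda$ of $u$ satisfies $|b|^2\le CE_B$.

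The single-valued map $u-\frac b{2\pi i}\log(z-z_B)$ satisfies the same $L^2$ estimate. By Poincar\'e's inequality and a cutoff, we can modify it in the inner half of the annulus and extend it by an affine map to $B$, so that $\int_{2B}\dist^2(D\,\cdot\,,\sqrt\rho\,SO(2))\le CE_B$. We call this \emph{filling} $B$.\medskip

\noindent\textbf{Step 2: Growing discs.} Two intersecting closed discs are merged by replacing them with a disc which contains both and whose radius is at most the sum of theirs. Start from the discs of radius $\ell^{1/10}$ about the points of $\mathcal B\cap D_{3\ell}$, merged until they are disjoint. A move consists in doubling all discs and merging until they are disjoint again. Call $B$ isolated in a move if $2B$ takes part in no merging. The annuli $2B\setminus B$ of isolated discs, over all moves, are disjoint. Let $J=\lfloor\frac1{10}\log_2\ell\rfloor$. During $2J$ moves all radii stay below $\ell^{1/3}$.

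Among the first $J$ moves there is one in which the number of discs drops by at most $3E/J$, and $\sum E_B\le3E/J$ over the isolated discs meeting $D_{2\ell}$. At most $6E/J$ discs are not isolated in this move. At most $CE/J$ isolated discs meeting $D_{2\ell}$ have $b\ne0$. Stop before this move, fill the isolated discs meeting $D_{2\ell}$ which have $b=0$, and discard the discs not meeting $D_{2\ell}$. We obtain a lattice map on $D_{2\ell}$ minus at most $CE/J$ discs, with $\int\dist^2(Du,\sqrt\rho\,SO(2))\le CE$.

If $c_0$ is small, fewer than $J/2$ discs remain. Perform $J$ moves starting from them. At least half of these moves involve no merging. In one such move, the discs $B_i$ whose doubles meet $D_\ell$ satisfy $\sum E_{B_i}\le CE/J$. Their periods belong to $\Lambda$, so
$$\sum|b_i|\le C\sum|b_i|^2\le CE/J\le C\sqrt E .$$

\noindent\textbf{Step 3: Conclusion.} The set $D_\ell\cup\bigcup2B_i$ is simply connected, and the monodromy about each $B_i$ is a translation. Hence $w=u-\sum\frac{b_k}{2\pi i}\log(z-z_{B_k})$ is single-valued on this set outside the $B_i$. Fill each $B_i$; the logarithms with $k\ne i$ are holomorphic on $2B_i$ and are left unchanged. We get $w\in H^1(D_\ell)$ with
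$$|\bar\partial w|\le d,\qquad\big||\partial w|-\sqrt\rho\big|\le d+\sum_k\frac{|b_k|}{|z-z_{B_k}|},\qquad\|d\|_{L^2}^2\le CE .$$
Let $h$ be $\partial w$ minus the Beurling transform of $\indic_{D_\ell}\bar\partial w$. Then $h$ is holomorphic on $D_\ell$ and $\|h-\partial w\|_{L^2}\le C\sqrt E$. Integration gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
If $\omega(t)/t$ is bounded, take $V=\log(1+|x|^2)$ and apply Theorem \ref{main}. Otherwise $\omega(t)/t\to\infty$ as $t\to0$, by concavity. Given integers $n_k$, put $R_k=\sqrt{n_k+1}$ and define $t_k$ by
$$t_k^2\,\omega(t_k)=\frac{\log R_k}{R_k}.$$
Choose the $n_k$ large and so sparse that the two ratios
$$\frac{\omega(t_{k+1})}{\omega(t_k)}\qquad\text{and}\qquad\frac{\omega(t_k)/t_k}{\omega(t_{k+1})/t_{k+1}}$$
are at most $1/2$ and tend to $0$. Fix $v\in C_c^\infty(B_{1/2})$ with $\Delta v=1$ on $B_{1/8}$. Let $\mathcal Z_k$ be a set of at least $ct_k^{-2}$ points such that the discs $B(z,3t_k)$ are disjoint and contained in $B_1$. With $c_*>0$ small, define
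$$V(x)=\log(1+|x|^2)+c_*\sum_k\omega(t_k)t_k^3\sum_{z\in\mathcal Z_k}v\Big(\frac{x-z}{t_k}\Big).$$
The series converges in $C^3$, and its third derivatives have modulus of continuity
$$Cc_*\sum_k\omega(t_k)\min(1,t/t_k)\le Cc_*\,\omega(t).$$
The function $\Delta V/4\pi$ is a positive probability density whose logarithmic potential is $-V/2$. It is therefore the equilibrium density $m_V$. For $c_*$ small, $V$ is admissible with modulus $\omega$, and $\Sigma=\ms$.

Let $\delta=t_k\omega(t_k)$ and $z\in\mathcal Z_k$. The terms of index greater than $k$ contribute $o(\delta)$ to $m_V$. The logarithm and the terms of index less than $k$ contribute a positive function with bounded gradient and second derivatives $o(\omega(t_k)/t_k)$. Hence there are an affine holomorphic function $g$, with bounded real part on $B(z,t_k)$, and a number $\delta'\ge c\delta$ such that
$$\sqrt{m_V}\,|e^{-g}|=1+\delta'(\Delta v)\Big(\frac{x-z}{t_k}\Big)+o(\delta)\quad\text{on }B(z,t_k).$$
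For holomorphic $h$ the function $|he^{-g}|$ is subharmonic, so its mean on $B(z,t_k/8)$ is at most its mean on $B(z,t_k)\setminus B(z,t_k/2)$. For $\sqrt{m_V}|e^{-g}|$, the first mean exceeds the second by $\delta'+o(\delta)$. The mean of $\big||h|-\sqrt{m_V}\big|$ on $B(z,t_k)$ is therefore at least $c\delta$.

Take $n=n_k$, $R=R_k$ and $\ell=Rt_k$. For large $k$ we have $n^{-1/4}\le t_k\le1$, so $\log\ell$ is comparable to $\log R$. Also $\delta\ell=\log R$. Lemma \ref{disloc}, applied to the discs centred at $Rz$, gives $E\ge c\log^2R$ for every $z\in\mathcal Z_k$. We sum over $z$, and use Lemma \ref{develop} and Proposition \ref{coer} with $M$ fixed. This yields
$$\Rem(n)+CR\ge ct_k^{-2}\log^2R=c\,\omega(t_k)R\log R\ge c\,\omega(n^{-1/4})\sqrt n\log n .$$
Since $R\le C\Rem(n)$ by Theorem \ref{main}, the theorem follows.\qed

\section{Consequence: the Remainder on the Sphere}\label{sec7}
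We prove Corollary \ref{sphere}. For $V(x)=\log(1+|x|^2)$ we have $\V=0$, $\Sigma=\ms$ and $m=1/\pi$. Theorem \ref{main} applies with $\omega(t)=t$, so $\Rem(n)$ has exact order $\sqrt n$. Here $I_V(\mu_V)=\hal$ and $-\hal\int m_V\log m_V=1+\hal\log\pi$, see \cite[Section 7.2]{BS}.

By the first formula in the proof of Lemma \ref{split} and rotation invariance, $\inf w_{n-1}$ is the minimal logarithmic energy of $n$ points of $\ms$. Thus $\E_{\log}(n)=\inf w_{n-1}-n(n-1)\log2$, and \eqref{exp} becomes
$$\E_{\log}(n)=\Big(\frac12-\log2\Big)n^2-\frac n2\log n+\Big(\alpha+\frac{\log\pi}2+\log2\Big)n+\Rem(n-1)+O(\log n).$$
The coefficient of $n$ equals $C_{BHS}$ by \cite[Section 7.3]{BS}, which completes the proof.\qed

\end{document}
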